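# The zero-dispersion limit of the periodic Benjamin–Ono equation: optimal data and the structure of the oscillations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mæhlen identified the zero-dispersion limit of the Benjamin–Ono equation on the circle for bounded data and left the case of $L^2$ data open. We prove the same formula for all data in $L\log L$, hence in every $L^p$ with $p>1$, and we show that below $L\log L$ the limit can fail to exist. For $L^2$ data we also determine exactly where the convergence is strong. Wherever the multivalued Burgers solution has finitely many branches, we prove that the solution is asymptotically a multiphase wave.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $dm=dx/2\pi$ and $D=-i\partial_x$. For $0<\varepsilon\le1$, let $u^\varepsilon$ be the real solution of
$$\partial_tu^\varepsilon+\partial_x\big((u^\varepsilon)^2-\varepsilon|D|u^\varepsilon\big)=0,\qquad u^\varepsilon(0)=u_0. \tag{1.1}$$
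For fixed $\varepsilon$, the solution map extends from smooth data to a continuous map $Y\to C([-T,T];Y)$. This holds for $Y=L^2$ [17], for $Y=H^s$ with $s>-\frac12$ [12], and for $Y=\mathcal X:=H^{-1/2,\sqrt{\log}}$ [13], where
$$\|u\|_{\mathcal X}^2=\sum_n\frac{\log(2+|n|)}{1+|n|}|\hat u(n)|^2 .$$
We check in Section 3 that $L\log L\subset\mathcal X$.

For $u_0\in L^1$ put
$$E(t,x)=\{y\in\mathbb R: y<u_0(x-2ty)\},\qquad \chi_t(x,y)=\mathbf 1_{E(t,x)}(y)-\mathbf 1_{y<0},$$
$$Z(t,x)=\int\chi_t(x,y)\,dy,\qquad Z_2(t,x)=\int2y\,\chi_t(x,y)\,dy,$$
where $Z_2$ is used only for $u_0\in L^2$. Let $\Omega(t)$ be the set of $x$ for which $E(t,x)$ equals, up to a null set,
$$E=(-\infty,a_0)\cup(b_1,a_1)\cup\dots\cup(b_N,a_N),\qquad a_0<b_1<a_1<\dots<a_N, \tag{1.2}$$
for some $N\ge0$. The endpoints are the branches of the multivalued Burgers solution. On $\Omega(t)$ we have $Z=\sum a_j-\sum b_j$ and $Z_2=\sum a_j^2-\sum b_j^2$. The function $Z$ is Brenier's transport-collapse of $u_0$ [2].

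### Previous results

On the line, the alternating-sum formula for the weak limit is due to Miller and Xu [15] for bell-shaped data; their paper [16] treats the conserved densities. Gérard [9] proved the formula on $L^2\cap L^\infty$, and Chen [3] for locally bounded $L^2$ data of sublinear growth. Gérard and He [10] extended it to the hierarchy. See [7] for a recent survey.

On the circle, Gassot [5, 6] treated bell-shaped data. The best result I know is Mæhlen's [14]: $u^\varepsilon\to Z$ in $C(\mathbb R;L^2_w)$ if $u_0$ is bounded, or locally semibounded and in $L^2$. Strong convergence is proved there for $C^1$ data up to the breaking time. General $L^2$ data are left open, because the Toeplitz operator $T_{u_0}$ need not be essentially self-adjoint.

The oscillations were described formally by Dobrokhotov and Krichever [4]. Blackstone, Gassot, Gérard and Miller [1] proved pointwise multiphase asymptotics, with explicit phases, for rational data on the line. They note that the problem is open without rationality.

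### New results

**Theorem 1 (weak limit).** Let $u_0\in L\log L$. More generally, let $u_0\in L^1\cap\mathcal X$ with $\max(u_0,0)\in L\log L$. Then $u^\varepsilon(t)\to Z(t)$ in $H^{-2}$, locally uniformly in $t$. If $u_0\in L^2$, the convergence holds in $C(\mathbb R;L^2_w)$.

**Theorem 2 (optimality).** Let $\Phi$ be a Young function with $\Phi(s)=o(s\log s)$ as $s\to\infty$. There is a nonnegative $u_0\in L^\Phi\cap\bigcap_{s<0}H^s$ such that, for every $T>0$, $u^\varepsilon$ has no limit in $\mathcal D'((0,T)\times\mathbb T)$.

**Theorem 3 (strong convergence).** Let $u_0\in L^2$. Then $u^\varepsilon(t)^2\rightharpoonup Z_2(t)$ weakly in $L^1$, locally uniformly in $t$. For every $t$ and every measurable $A\subset\mathbb T$,
$$\lim_{\varepsilon\to0}\int_A|u^\varepsilon(t)-Z(t)|^2dm=2\int_A\int_{E(t,x)\triangle(-\infty,Z(t,x))}|y-Z(t,x)|\,dy\,dm(x).$$
Thus $u^\varepsilon(t)$ converges in $L^2(A)$ if and only if $E(t,x)$ is a half-line, up to a null set, for almost every $x\in A$.

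For $E$ as in (1.2), put $\kappa_j=a_j-b_j$, $\omega_j=a_j^2-b_j^2$, and
$$G_E(z)=\frac{\prod_{j=1}^N(z-b_j)}{\prod_{j=0}^N(z-a_j)}=\sum_{j=0}^N\frac{\alpha_j}{z-a_j},\qquad\beta_j=-G_E'(b_j).$$
Then $\alpha_j,\beta_j>0$ and $\sum\alpha_j=1$. For $\theta\in\mathbb T^N$ and $1\le j,l\le N$ define
$$M_{jl}(\theta)=\frac{b_j-a_0}{a_j-a_0}\sqrt{\frac{\beta_j}{\alpha_j}}\,e^{i\theta_j}\delta_{jl}+\frac1{a_l-b_j},$$
$$U_E(\theta)=a_0+\sum_j\kappa_j-2\operatorname{Im}\,\kappa\cdot\nabla_\theta\log\det M(\theta).$$
The matrix $M$ is invertible by Lemma 6.1. The function $U_E(\theta+\kappa X-\omega\tau)$ is the $N$-phase wave of [4]. For $N=0$ it is the constant $a_0$. For $N=1$ it is the periodic wave
$$U_E(\theta)=a_0+\kappa_1\frac{1-\gamma^2}{|1+\gamma e^{i\theta}|^2},\qquad\gamma^2=\frac{b_1-a_0}{a_1-a_0}.$$

**Theorem 4 (multiphase structure).** Let $u_0\in L^2$ and $t\in\mathbb R$, and let $\nu$ be a compactly supported probability measure on $\mathbb R^2$. With $E=E(t,x)$,
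$$\lim_{\varepsilon\to0}\int_{\Omega(t)}\min_{\theta\in\mathbb T^N}\int\big|u^\varepsilon(t+\varepsilon\tau,x+\varepsilon X)-U_E(\theta+\kappa X-\omega\tau)\big|^2d\nu(\tau,X)\,dm(x)=0 .$$
If $u_0\in BV(\mathbb T)$, then $\Omega(t)$ has full measure for every $t$.

**Corollary 5 (Young measure).** Let $u_0\in L^2$. Let $\Omega^*(t)\subset\Omega(t)$ be the set where $\kappa_1,\dots,\kappa_N$ are rationally independent, which is automatic for $N\le1$. For continuous $F$ with $|F(v)|\le C(1+v^2)$,
$$F(u^\varepsilon(t,x))\rightharpoonup(2\pi)^{-N}\int_{\mathbb T^N}F\big(U_{E(t,x)}(\theta)\big)\,d\theta\quad\text{weakly in }L^1(\Omega^*(t)).$$

Unlike [1], Theorem 4 gives neither the phases nor a rate, but it needs no smoothness of the data.

The proofs never take a limit of the group generated by the Lax operator. They follow its local density of states instead. This density is freely transported up to $O(\varepsilon)$, and a variational inequality recovers the solution from it. Moll [18] studied the small-dispersion limit of the corresponding global spectral data.

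## 2. The Lax operator

In this section $u$ is smooth and real. Let $\Pi$ be the projection of $L^2(m)$ onto the Hardy space $L^2_+$. Put $T_gf=\Pi(gf)$, $S=T_{e^{ix}}$ and $f\otimes g=\langle\cdot,g\rangle f$.

For a trace class operator $A$, define $\operatorname{diag}A\in L^1$ by $\int g\operatorname{diag}A\,dm=\operatorname{Tr}(T_gA)$ for $g\in L^\infty$. This map preserves positivity and satisfies $\|\operatorname{diag}A\|_{L^1}\le\|A\|_{\rm tr}$. Also $\operatorname{diag}(f\otimes g)=f\bar g$, and $\operatorname{diag}(T_hAT_h^*)=|h|^2\operatorname{diag}A$ for bounded $h\in L^2_+$.

Let $L=L[u]=T_u-\varepsilon D$ on $L^2_+$; this is minus the usual Lax operator. It has eigenvalues $\lambda_0\ge\lambda_1\ge\cdots$ and an orthonormal eigenbasis $(f_n)$. We have
$$L1=\Pi u,\qquad LS=S(L-\varepsilon)+1\otimes S^*\Pi u. \tag{2.1}$$
So $L-\varepsilon=S^*LS$ is a compression of $L$ to codimension one. As in [11], min–max gives $\lambda_{n+1}\le\lambda_n-\varepsilon$.

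The *local density of states* is the measure
$$\rho[u]=\varepsilon\sum_n|f_n(x)|^2\,dm(x)\,\delta_{\lambda_n}(dy)$$
on $\mathbb T\times\mathbb R$. For test functions $g,\phi$ and intervals $I$,
$$\int g(x)\phi(y)\,d\rho=\varepsilon\operatorname{Tr}(T_g\phi(L)),\qquad\rho(\mathbb T\times I)\le|I|+\varepsilon. \tag{2.2}$$

We use the structure behind Gérard's explicit formula [8]. Let $u$ be a smooth solution of (1.1), and write $L(t)=L[u(t)]$. For all $t,t'$ there is a unitary $V$ with
$$V1=1,\qquad VL(t)=L(t')V,\qquad V^*SV=S\,e^{i(t'-t)(2L(t)-\varepsilon)}. \tag{2.3}$$
Indeed, for $\varepsilon=1$ and $B=i(T_{|D|u}-T_u^2)$, the identities used in [8] read
$$\dot L=[B,L],\qquad B1=-iL^21,\qquad[S^*,B]=i\big((L-1)^2S^*-S^*L^2\big).$$
Solve $\dot U=BU$ with $U(t)=I$, and take $V=U(t')e^{i(t'-t)L(t)^2}$. Scaling gives (2.3) for general $\varepsilon$.

For $z\notin\mathbb R$ put $R_z=(z-L)^{-1}$, $w_z=R_z1$, $G(z)=\langle w_z,1\rangle$ and $K_z=R_z-SR_{z+\varepsilon}S^*$.

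**Lemma 2.1.** We have
$$K_z=\frac{w_z\otimes w_{\bar z}}{G(z)},\qquad\operatorname{diag}K_z=\varepsilon\sum_n\frac{|f_n|^2}{(z-\lambda_n)(z+\varepsilon-\lambda_n)},\qquad\|[S^*,R_z]\|_{\rm tr}\le\frac{2+\pi}{|\operatorname{Im}z|}.$$

*Proof.* By (2.1), the range of $(z-L)K_z$ consists of constants. Since $K_z^*=K_{\bar z}$, the operator $K_z$ is a multiple of $w_z\otimes w_{\bar z}$. The relation $K_z1=w_z$ fixes the multiple. In particular $\|K_z\|_{\rm tr}=\|K_z\|\le2/|\operatorname{Im}z|$.

The intervals $(\lambda_n-\varepsilon,\lambda_n)$ are disjoint, so
$$\|R_z-R_{z+\varepsilon}\|_{\rm tr}\le\int|z-y|^{-2}dy=\pi/|\operatorname{Im}z|.$$
The last claim now follows from $[S^*,R_z]=S^*K_z-(R_z-R_{z+\varepsilon})S^*$.

Finally, let $A=R_{z+\varepsilon}$. Then $A-SAS^*=K_z-(R_z-R_{z+\varepsilon})$ is trace class. For $l\ge0$, the trace of $S^{*l}(A-SAS^*)$ telescopes to $\lim_n\langle Ae^{inx},e^{i(n+l)x}\rangle$, which is zero because $A$ is compact. The same holds for $A^*$. Hence $\operatorname{diag}(A-SAS^*)=0$, which gives the second claim. ∎

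For $\phi\in C_c^\infty(\mathbb R)$, the Helffer–Sjöstrand formula gives $\phi(y)=\int(z-y)^{-1}d\mu_\phi(z)$. Here $\mu_\phi$ has bounded support, and $\int|\operatorname{Im}z|^{-3}d|\mu_\phi|$ is bounded for $\phi$ in bounded subsets of $C_c^\infty$. Therefore
$$K[\phi]:=\phi(L)-S\phi(L-\varepsilon)S^*=\int K_z\,d\mu_\phi(z),\qquad\|[S^*,\phi(L)]\|_{\rm tr}\le C_\phi, \tag{2.4}$$
with $C_\phi$ independent of both $u$ and $\varepsilon$.

For $|p|<1$ put
$$k_p=\frac{\sqrt{1-|p|^2}}{1-\bar pe^{ix}},\qquad\Theta_p=\frac{e^{ix}-p}{1-\bar pe^{ix}},\qquad P_p=|k_p|^2 .$$
Then $P_p$ is the Poisson kernel, $|\Theta_p|=1$, $D\Theta_p=P_p\Theta_p$, and $L^2_+=\mathbb Ck_p\oplus\Theta_pL^2_+$ orthogonally.

**Lemma 2.2.** For all $y\in\mathbb R$ and $|p|<1$,
$$\int P_pu\,dm\le y+\int_{\mathbb T\times(y,\infty)}P_p\,d\rho[u]+\frac{\varepsilon|p|^2}{1-|p|^2}.$$

*Proof.* Let $n$ be the number of eigenvalues above $y$, so that $\lambda_n\le y$. Apply Ky Fan's variational principle to the orthonormal family $k_p,\Theta_pf_0,\dots,\Theta_pf_{n-1}$:
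$$\sum_{j\le n}\lambda_j\ge\int P_pu\,dm-\frac{\varepsilon|p|^2}{1-|p|^2}+\sum_{j<n}\Big(\lambda_j-\varepsilon\int P_p|f_j|^2dm\Big).$$
Cancel $\sum_{j<n}\lambda_j$. ∎

## 3. Proof of Theorem 1

Write $\rho^\varepsilon\Rightarrow f$ if $\rho^\varepsilon\to f\,dm\,dy$ vaguely and $\lim_{Y\to\infty}\limsup_\varepsilon\rho^\varepsilon(\mathbb T\times(Y,\infty))=0$. The restrictions to each set $\mathbb T\times(y,\infty)$ then converge against bounded continuous functions.

**Proposition 3.1.** Let $u^\varepsilon$ be smooth solutions whose data may depend on $\varepsilon$. Suppose that, for some $\xi\in L^1(\mathbb T\times\mathbb R)$,
$$\rho[u^\varepsilon(0)]\Rightarrow\mathbf 1_{y<0}+\xi,\qquad\int u^\varepsilon(0)\,dm\to\iint\xi\,dy\,dm .$$
Put $\xi_t(x,y)=\xi(x-2ty,y)$. Then $\rho[u^\varepsilon(t_\varepsilon)]\Rightarrow\mathbf 1_{y<0}+\xi_t$ whenever $t_\varepsilon\to t$. Moreover $u^\varepsilon(t)\to\int\xi_t\,dy$ in $H^{-2}$, locally uniformly in $t$.

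*Proof.* Let $L=L[u^\varepsilon(0)]$ and $e(y)=e^{-it(2y-\varepsilon)}$. Fix $n\ge0$ and $\phi\in C_c^\infty$. Applying (2.4) successively to $\phi,e\phi,\dots,e^{n-1}\phi$ gives
$$(e(L)S^*)^n\phi(L)=(e^n\phi)(L)S^{*n}+O(1)$$
in trace norm, locally uniformly in $t$. By (2.2) and (2.3),
$$\int e^{-inx}\phi(y)\,d\rho[u^\varepsilon(t)]=\int e^{-in(x+2ty)}\phi(y)\,d\rho[u^\varepsilon(0)]+O(\varepsilon).$$
Conjugation covers $n<0$, so vague convergence follows. The tail condition persists because the eigenvalues are conserved.

Let $t_\varepsilon\to t$ and $v=\int\xi_t\,dy$, and fix $0<r<1$. In Lemma 2.2, let first $\varepsilon\to0$ and then $y\to-\infty$. This gives
$$\limsup_{\varepsilon\to0}\max_{|p|=r}\int P_p\,(u^\varepsilon(t_\varepsilon)-v)\,dm\le0 .$$
The mean of this Poisson integral over $|p|=r$ tends to zero, because the mean of $u^\varepsilon$ is conserved. So the Poisson integral tends to zero in $L^1$ of that circle, and every Fourier coefficient of $u^\varepsilon(t_\varepsilon)-v$ tends to zero.

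Lemma 2.2 with $y=0$ also bounds the $L^1$ norm of the Poisson integral of $u^\varepsilon(t)$ on $|p|=r$ by $C+2\varepsilon r^2/(1-r^2)$. Choosing $r^2=|n|/(|n|+1)$ gives $|\hat u^\varepsilon(t,n)|\le C(1+|n|)$. Dominated convergence yields convergence in $H^{-2}$. It is locally uniform because $t_\varepsilon\to t$ was arbitrary and the limit is continuous in $t$. ∎

**The embedding $L\log L\subset\mathcal X$.** If $m(A)=a>0$, the Fourier coefficients of $\mathbf 1_A$ are bounded by $a$ and their squared moduli sum to $a$. Splitting at $|n|=1/a$ gives $\|\mathbf 1_A\|_{\mathcal X}\le Ca\log(e/a)$. By the layer-cake formula,
$$\|u\|_{\mathcal X}\le C\int_0^\infty a(s)\log(e/a(s))\,ds,\qquad a(s)=m(|u|>s).$$
This is finite for $u\in L\log L$, as one sees by separating the $s$ with $a(s)\le(1+s)^{-2}$.

**Reduction to smooth data.** Replace $u_0$ by a Fejér mean $u_0^\varepsilon$. Let its order tend to infinity so fast that the two solutions differ by at most $\varepsilon$ for $|t|\le1/\varepsilon$. The difference is measured in $\mathcal X$, or in $L^2$ if $u_0\in L^2$. This does not affect the conclusions of Theorems 1, 3 and 4, so in their proofs $u^\varepsilon$ denotes this smooth solution.

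Theorem 1 now follows from Proposition 3.1, the next proposition, and conservation of the $L^2$ norm.

**Proposition 3.2.** Under the hypotheses of Theorem 1, $\rho[u_0^\varepsilon]\Rightarrow\mathbf 1_{y<u_0(x)}$.

*Proof.* Let $n_+$ denote the number of positive eigenvalues. We first show that, for smooth $h\ge0$,
$$\limsup_{\varepsilon\to0}\varepsilon\,n_+(T_h-\varepsilon D)\le\int h\,dm. \tag{3.1}$$
Let $\eta>0$. A Riemann sum for a Poisson integral of $h+\eta/2$ gives a finite sum $\sum c_iP_{p_i}\ge h$, with $c_i>0$ and $\sum c_i\le\int h\,dm+\eta$. Put $\Theta=\prod\Theta_{p_i}^{\lceil c_i/\varepsilon\rceil}$. Then $\varepsilon\bar\Theta D\Theta\ge h$, so the form of $T_h-\varepsilon D$ is nonpositive on $\Theta L^2_+$. This subspace has codimension $\sum\lceil c_i/\varepsilon\rceil$, which proves (3.1).

Next we use Shargorodsky's Solomyak-type estimate [19]. For $W\ge0$, it says that the form $\langle|D|f,f\rangle-\int W|f|^2dm$ on the circle has at most $1+C\|W\|_{L\log L}$ negative eigenvalues. Restricting to $L^2_+$ gives the same bound for $n_+(T_W-D)$.

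Fix $y$, and let $g=(u_0-y)_+\in L\log L$. Let $g^\varepsilon$ be its Fejér mean of the same order as $u_0^\varepsilon$. Then $u_0^\varepsilon-y\le g^\varepsilon$, and $g^\varepsilon\to g$ in $L\log L$. For smooth $h\ge0$ and $0<\eta<1$,
$$L[u_0^\varepsilon]-y\le\big(T_h-(1-\eta)\varepsilon D\big)+\big(T_{|g^\varepsilon-h|}-\eta\varepsilon D\big).$$
Since $n_+$ is subadditive,
$$\limsup_{\varepsilon\to0}\rho[u_0^\varepsilon](\mathbb T\times(y,\infty))\le\frac{\int h\,dm}{1-\eta}+\frac C\eta\|g-h\|_{L\log L}.$$
Letting $h\to g$ and then $\eta\to0$ bounds the left side by $\int g\,dm$.

Let $\mu$ be a weak limit point of the $x$-marginals of $\rho[u_0^\varepsilon]$ restricted to $\mathbb T\times(y,\infty)$. By Lemma 2.2, the Poisson integral of $\mu-(u_0-y)m$ is nonnegative, so $\mu\ge(u_0-y)m$. Since also $\mu\ge0$, we get $\mu\ge g\,m$. The mass bound forces $\mu=g\,m$. This holds for every $y$, which proves the proposition. ∎

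## 4. Proof of Theorem 2

We add to the data small, rapidly oscillating bumps that change the density of states by a fixed amount. Multiples of the Poisson kernel were used in a related way in [12] to prove ill-posedness.

**The bumps.** Let $0<r<1$ and $\ell=-\log(1-r^2)$. The top eigenvalue of $cT_{P_r}-D$ is continuous in $c$, vanishes at $c=0$, and is at least $c$. Choose $c\in(0,1]$ so that it equals $1$, and put $q=cP_r$.

The function $f=-\log(1-re^{ix})$ satisfies $\langle Df,f\rangle=\ell$, $\|f\|^2\le2$ and $\int P_r|f|^2dm\ge\ell^2$. Hence $c\le(\ell+2)/\ell^2$. Also $q\le4e^\ell$. By convexity, for each $A>0$,
$$\int\Phi(Aq)\,dm\le c\,\frac{\Phi(4Ae^\ell)}{4e^\ell}\to0\qquad(r\to1).$$
So both $\int q\,dm=c$ and $\|q\|_{L^\Phi}$ can be made arbitrarily small.

Let $1=\ell_0>\ell_1>\cdots$ be the eigenvalues of $T_q-D$, with orthonormal eigenfunctions $\varphi_n$. Put
$$\mathcal B=\bigcup_n(\ell_n-1,\ell_n),\qquad\xi_q=\mathbf 1_{\mathcal B}-\mathbf 1_{y<0}.$$
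Then $\xi_q=0$ on $(1,\infty)$, $\xi_q=1$ on $(0,1)$, and $\xi_q\le0$ on $(-\infty,0)$. The trace formula of Gérard and Kappeler [11] says that $\ell_n+n\to\int q\,dm$. Hence $\int\xi_q=c$ and $\int|\xi_q|\le2$.

**A two-scale limit.** Fix $q$ and a smooth real $v$. We claim that, as $1/\varepsilon\to\infty$ through the integers,
$$\rho[v+q(\cdot/\varepsilon)]\Rightarrow\mathbf 1_{\mathcal B}(y-v(x)). \tag{4.1}$$
The operator $L^0=L[q(\cdot/\varepsilon)]$ has the eigenbasis $e^{ijx}\varphi_n(x/\varepsilon)$, $0\le j<1/\varepsilon$, with eigenvalues $\ell_n-\varepsilon j$. This proves (4.1) for $v=0$.

In general, let $R^0=(z-L^0)^{-1}$ with $|\operatorname{Im}z|>\|v\|_\infty$, and let $g$ be smooth. Insert $R_z=\sum_n(R^0T_v)^nR^0$ in $\varepsilon\operatorname{Tr}(T_gR_z^2)$. The series converges uniformly in $\varepsilon$, because $\varepsilon\|R^0\|_{\rm HS}^2$ is bounded by (2.2).

By Lemma 2.1 and the Fourier series of $v$, the trace norm of $[T_v,R^0]$ is bounded. The fixed operator $T_gT_v^n-T_{gv^n}$ is trace class. So each of the $n+1$ terms of order $n$ equals $\varepsilon\operatorname{Tr}(T_{gv^n}(R^0)^{n+2})+O(\varepsilon)$. Using the case $v=0$ and summing,
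$$\varepsilon\operatorname{Tr}(T_gR_z^2)\to\int_{\mathbb T}\int_{\mathcal B}\frac{g(x)}{(z-y-v(x))^2}\,dy\,dm .$$
All the measures involved vanish for $y>1+\|v\|_\infty$. Analytic continuation and Stieltjes inversion therefore give (4.1).

Let $c_\varepsilon[v](t)$ be the Fourier coefficient at frequency $1$ of the solution with data $v$. Let $c_0[v](t)$ be that of the corresponding $Z$. Proposition 3.1 and (4.1) give, uniformly on $[0,1]$,
$$c_\varepsilon[v+q(\cdot/\varepsilon)]\to c_0[v]+\Gamma_v\,\Xi_q, \tag{4.2}$$
where
$$\Gamma_v(t)=\int e^{-i(x+2tv(x))}dm,\qquad\Xi_q(t)=\int e^{-2ity}\xi_q(y)\,dy .$$
Both $c_0[v]$ and $\Gamma_v$ depend continuously on $v\in L^1$, uniformly on $[0,1]$.

**The construction.** Start with $v_0=1+\cos x$ and $\eta_1=1$. Given $v_{j-1}$ and $\eta_j$, make the following choices, with all estimates in $t$ uniform on $[0,1]$.

1. Choose a bump $q_j$, and then an integer $1/\varepsilon_j>j$, so that $v_j=v_{j-1}+q_j(\cdot/\varepsilon_j)$ satisfies
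$$\|v_j-v_{j-1}\|_{L^\Phi}+\|v_j-v_{j-1}\|_{H^{-1/(j+2)}}<\eta_j,\qquad\big|c_{\varepsilon_j}[v_j]-c_0[v_{j-1}]-\Gamma_{v_{j-1}}\Xi_{q_j}\big|<\tfrac1j .$$
This is possible by (4.2) and because $q(\cdot/\varepsilon)$ tends to its mean in $H^s$ for $s<0$.
2. By Theorem 1, choose $\varepsilon_j'<1/j$ with $|c_{\varepsilon_j'}[v_j]-c_0[v_j]|<1/j$.
3. By well-posedness, choose $\eta_{j+1}\le\eta_j/2$ so that changing $v_j$ by at most $2\eta_{j+1}$ in $H^{-1/3}$ changes $c_{\varepsilon_j}$ and $c_{\varepsilon_j'}$ by less than $1/j$.

Then $u_0=\lim v_j$ is nonnegative and lies in $L^\Phi\cap\bigcap_{s<0}H^s$. Moreover $c_{\varepsilon_j'}[u_0]\to c_0[u_0]$.

Along a subsequence, $\xi_{q_j}$ converges weak-$*$ in $L^\infty$ to some $\xi_\infty\in L^1$, which equals $1$ on $(0,1)$ and $0$ on $(1,\infty)$. Put $\Xi_\infty(t)=\int e^{-2ity}\xi_\infty\,dy$. The functions $\Xi_{q_j}$ are uniformly bounded and converge to $\Xi_\infty$ as distributions. So along this subsequence
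$$c_{\varepsilon_j}[u_0]\to c_0[u_0]+\Gamma_{u_0}\Xi_\infty\quad\text{weak-}*\text{ in }L^\infty(0,1).$$

The function $\Xi_\infty$ is not identically zero, and it is the continuous boundary value of a function holomorphic in the upper half-plane. It therefore vanishes on no interval. Also $\Gamma_{u_0}(0)=0$ and $\Gamma_{u_0}'(0)=-2i\hat u_0(1)=-i$, so $\Gamma_{u_0}(t)\ne0$ for small $t>0$. The two subsequential limits thus differ on every interval $(0,T)$. ∎

## 5. Proof of Theorem 3

From now on $u_0\in L^2$, and constants may depend on $\|u_0\|_{L^2}$. Write $u=u^\varepsilon(t)$, $L=L[u]$ and $\|g\|_L=\|g\|+\|Lg\|$.

**Lemma 5.1.** Let $J$ be unitary with $J^*SJ=SQ$, where $Q=e^{i(h_1(2L-\varepsilon)-h_2)}$ and $h_1,h_2\in\mathbb R$. Then, for $n\ge0$,
$$\|S^nJg-JS^ng\|\le Cn^2(|h_1|+|h_2|)\|g\|_L .$$

*Proof.* By (2.1), $\|S^jg\|_L\le C(1+j)\|g\|_L$. Also $\|(Q-1)g\|\le C(|h_1|+|h_2|)\|g\|_L$. Now use
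$$(SQ)^n-S^n=\sum_{j<n}(SQ)^{n-1-j}S(Q-1)S^j.\qquad∎$$

**Step 1: a uniform approximation.** For $z=\pm i\Lambda$ put $g_z=zR_z\Pi u=z^2w_z-z$. Then $g_z-\Pi u=LR_z\Pi u$, and by (2.3) its norm is independent of $t$. At $t=0$, for any polynomial $h\in L^2_+$, this norm is at most
$$\|\Pi u_0^\varepsilon-h\|+\Lambda^{-1}\big(\|u_0\|\,\|h\|_\infty+\|Dh\|\big).$$
The Fejér means of $u_0$ form a precompact set in $L^2$, so
$$\lim_{\Lambda\to\infty}\sup_{\varepsilon,t}\|g_{\pm i\Lambda}-\Pi u\|=0. \tag{5.1}$$

**Step 2: uniform integrability.** For $A\ge1$ let $R=R_{iA}$ and $R^0=(iA+\varepsilon D)^{-1}$. From $R=R^0+R^0T_uR$ we get
$$(1+L^2)^{-1}\le A^2RR^*\le2A^2R^0R^{0*}+2R^0T_u^2R^{0*}.$$
The function $\operatorname{diag}(R^0R^{0*})$ is the constant $\sum_{n\ge0}(A^2+\varepsilon^2n^2)^{-1}\le3/(\varepsilon A)$. The trace of $R^0T_u^2R^{0*}$ is at most $\|u\|^2$ times this constant. Hence
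$$\varepsilon\sum_n\frac{|f_n|^2}{1+\lambda_n^2}\le6A+h_A,\qquad\|h_A\|_{L^1}\le6\|u\|^2/A .$$
Since $A$ is arbitrary, the left side is uniformly integrable over all $\varepsilon$ and $t$.

By Lemma 2.1, the same holds for $w_z\overline{w_{\bar z}}=G(z)\operatorname{diag}K_z$ for each fixed $z$. As $w_z$ is bounded in $L^2$, it also holds for $g_z\overline{g_{\bar z}}$. By (5.1), the family $|\Pi u|^2$ is uniformly integrable, and so is the family $u^\varepsilon(t)^2$.

**Step 3: identification.** For $n\ge1$,
$$\widehat{u^2}(n)=2\langle\Pi u,S^n\Pi u\rangle+\sum_{0<j<n}\hat u(j)\hat u(n-j).$$
By (1.1), each $\hat u(j)$ is Lipschitz in $t$, uniformly in $\varepsilon$. By (2.3) and Lemma 5.1, so is $\langle g_z,S^ng_z\rangle$ for fixed $z$. With (5.1), this shows that the bounded functions $t\mapsto\widehat{u^2}(t,n)$ are equicontinuous.

Equation (1.1) and Theorem 1 show that these functions converge in $\mathcal D'(\mathbb R)$ to
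$$\frac in\,\partial_t\hat Z(t,n)=\frac in\,\partial_t\iint\chi_0(x,y)e^{-in(x+2ty)}dy\,dm=\widehat{Z_2}(t,n).$$
The convergence is therefore locally uniform. The case $n=0$ is conservation of the $L^2$ norm. With Step 2, this gives weak convergence in $L^1$, locally uniformly in $t$.

It follows that $\int_A|u^\varepsilon-Z|^2dm\to\int_A(Z_2-Z^2)\,dm$. The function $\mathbf 1_{E(t,x)}-\mathbf 1_{y<Z}$ has integral zero in $y$, and it has the sign of $y-Z$. Thus
$$Z_2-Z^2=2\int|y-Z|\,\big|\mathbf 1_{E(t,x)}-\mathbf 1_{y<Z}\big|\,dy .\qquad∎$$

## 6. Proof of Theorem 4

We first characterize $U_E$ by a linear system. Its equations are gluing conditions for a Baker–Akhiezer function, as in [4].

**Lemma 6.1.** For every $\theta\in\mathbb T^N$, the system
$$\sum_{i=0}^NA_i=1,\qquad\sum_{i=0}^N\frac{A_i}{b_j-a_i}=\sqrt{\frac{\beta_j}{\alpha_j}}\,e^{i\theta_j}A_j\quad(1\le j\le N) \tag{6.1}$$
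has an invertible matrix, and $M(\theta)$ is invertible. The solution satisfies
$$U_E(\theta)=2\operatorname{Re}\sum a_iA_i-a_0-\sum\kappa_j .$$

*Proof.* Put $w(z)=\sum A_i/(z-a_i)$. If $A$ solves the homogeneous system, then $w=O(z^{-2})$. So the residues of $(z-a_0)w(z)\overline{w(\bar z)}/G_E(z)$ sum to zero:
$$0=\sum_{j\ge1}\Big((a_j-a_0)\frac{|A_j|^2}{\alpha_j}-(b_j-a_0)\frac{|w(b_j)|^2}{\beta_j}\Big)=\sum_{j\ge1}\kappa_j\frac{|A_j|^2}{\alpha_j}.$$
Hence $A=0$.

Now let $\sum A_i=1$ and $B_l=(a_l-a_0)A_l$. Then $(z-a_0)w=1+\sum_lB_l/(z-a_l)$, so the remaining equations in (6.1) are equivalent to $MB=(1,\dots,1)^T$. In particular $M$ is invertible.

Multiply the identity $(a_l-b_j)M_{jl}=1-i\kappa\cdot\nabla_\theta M_{jl}$ by $(M^{-1})_{lj}$ and sum over $j,l$. This gives
$$\sum\kappa_j=\sum B_l-i\kappa\cdot\nabla_\theta\log\det M .$$
Since $\sum a_iA_i=a_0+\sum B_l$, the formula follows. ∎

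**Lemma 6.2.** For $f,h\in L^1(\nu)$,
$$\min_\theta\|h-e^{i\theta}f\|_{L^1(\nu)}^2\le4\iint\big|f(s)\overline{f(s')}-h(s)\overline{h(s')}\big|\,d\nu(s)\,d\nu(s').$$

*Proof.* Call the double integral $\eta$. By symmetry assume $a:=\|f\|_1\ge\|h\|_1$. Write $c=\int h\,\overline{\operatorname{sgn}f}\,d\nu=|c|e^{i\theta}$, so that $|c|\le a$. Testing against $\operatorname{sgn}f$ in one variable, and then in both, gives $\|af-\bar ch\|_1\le\eta$ and $a^2-|c|^2\le\eta$. Hence
$$a\|f-e^{-i\theta}h\|_1\le\eta+(a-|c|)a\le2\eta .$$
Combine this with $\|f-e^{-i\theta}h\|_1\le2a$. ∎

**Notation.** Fix $t$, and let $L=L[u^\varepsilon(t)]$. For $s=(\tau,X)$ in $\Sigma=\operatorname{supp}\nu\cup\{0\}$ put
$$u^s(x)=u^\varepsilon(t+\varepsilon\tau,x+\varepsilon X),\qquad e_s(y)=e^{i(yX-y^2\tau)},\qquad J_s=e^{i\varepsilon XD}V,$$
where $V$ is given by (2.3) with $t'=t+\varepsilon\tau$. Then $J_s^*SJ_s=Se^{i\varepsilon(\tau(2L-\varepsilon)-X)}$, and so
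$$J_s1=1,\qquad J_sL=L[u^s]J_s,\qquad SJ_se_s(L)=J_sS\,e_s(L-\varepsilon). \tag{6.2}$$

**Step 1: localization.** For each $N$, the endpoints parametrize the functions $\mathbf 1_E-\mathbf 1_{y<0}\in L^1$ continuously and injectively. So $\Omega(t)$ is measurable, and $N$ and the endpoints are measurable functions of $x$. Define
$$\delta^\varepsilon(x;E)=\min\Big(1,\ \min_\theta\int|u^s(x)-U_E(\theta+\kappa X-\omega\tau)|\,d\nu(s)\Big).$$
Let $\delta$ be a weak-$*$ limit of $\mathbf 1_{\Omega(t)}(x)\,\delta^\varepsilon(x;E(t,x))$ along a sequence $\varepsilon\to0$. We shall show that $\delta=0$.

Almost every $x_0\in\Omega(t)$ has the following properties:

- it is a Lebesgue point of $\delta$, and of $x\mapsto\chi_t(x,\cdot)\in L^1((1+|y|)dy)$;
- it is a density point of the part of $\Omega(t)$ with the same $N$;
- the endpoints are approximately continuous at $x_0$.

Fix such a point. Write $E$, $Z$, $Z_2$ for the values at $(t,x_0)$, and put $p=re^{ix_0}$, $k=k_p$, $P=P_p$.

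Let $r\to1$ so slowly along our sequence that $\varepsilon(1-r)^{-4}\to0$ and, uniformly in $s\in\Sigma$,
$$\int P(x)\phi(y)\,d\rho[u^s]\to\int_E\phi\,dy\quad\text{for continuous }\phi=O\big((1+y^2)^{-1}\big), \tag{6.3}$$
$$\int Pu^s\,dm\to Z,\qquad\int P\,(u^s)^2dm\to Z_2,\qquad\int P\,\delta^\varepsilon(\cdot\,;E)\,dm\to\delta(x_0). \tag{6.4}$$
Each limit holds if we let first $\varepsilon\to0$ and then $r\to1$. This follows from Section 3, (2.2), Theorem 3 and the choice of $x_0$; the last limit also uses the continuity of $U_E$ in the endpoints. Statement (6.3) is weak convergence of finite measures weighted by $(1+y^2)^{-1}$, which is metrizable. A diagonal choice of $r$ therefore exists. All $o(1)$ terms in Steps 2–5 refer to this joint limit.

**Step 2: the spectral measure of $k$.** Since $k$ is a normalized reproducing kernel, $T_uk=hk$ for real $u$, where $h=\Pi u+\overline{(\Pi u)(p)}-\hat u(0)$. We have $h(p)=\int Pu\,dm$ and $2\operatorname{Re}h=u+h(p)$. Using $\int Ph^2dm=h(p)^2$, we obtain
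$$u=2\operatorname{Re}\frac{T_uk}k-\int Pu\,dm,\qquad\|T_uk\|^2=\frac12\int Pu^2dm+\frac12\Big(\int Pu\,dm\Big)^2. \tag{6.5}$$
As $\varepsilon\|Dk\|\to0$, (6.4) gives
$$\|L[u^s]k\|^2\to\tfrac12(Z_2+Z^2)=\sum\alpha_ja_j^2. \tag{6.6}$$
The last equality comes from the expansion $zG_E(z)=\exp\big(Z/z+Z_2/(2z^2)+\cdots\big)$.

For every bounded operator $A$,
$$A-T_{\Theta_p}AT_{\Theta_p}^*=T_k(A-SAS^*)T_k^* .$$
To check this, multiply by $1-\bar pS$ on the left and by $1-pS^*$ on the right. Put $K_z^p=T_kK_zT_k^*$. Taking $A=R_z$ gives
$$\big\|K_z^p-\big(R_z-T_{\Theta_p}R_zT_{\Theta_p}^*\big)\big\|\le\varepsilon\|k\|_\infty^2|\operatorname{Im}z|^{-2}. \tag{6.7}$$
Since $T_{\Theta_p}^*k=0$, it follows that $K_z^pk=R_zk+o(1)$ and $(K_z^p)^*k=R_{\bar z}k+o(1)$.

Every rank-one operator $K$ satisfies $\langle Kk,k\rangle K=Kk\otimes K^*k$. With $G_p(z)=\langle R_zk,k\rangle$, we thus have, in trace norm,
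$$G_p(z)K_z^p=R_zk\otimes R_{\bar z}k+o(1). \tag{6.8}$$
By Lemma 2.1 and (6.3),
$$\operatorname{Tr}K_z^p\to\int_E(z-y)^{-2}dy=-G_E'(z)/G_E(z).$$
Taking traces in (6.8) gives $G_p'=G_pG_E'/G_E+o(1)$.

The spectral measures of $L$ at $k$ are probability measures, and they are tight by (6.6). The Cauchy transform of any limit point is a constant multiple of $G_E$ on the upper half-plane. Its behaviour at infinity forces the constant to be $1$. So the spectral measures converge to $\sum\alpha_j\delta_{a_j}$.

**Step 3: a finite-dimensional approximation.** Choose small disjoint open intervals $I_j\ni a_j$, and put $F_j=\mathbf 1_{I_j}(L)k$. By Step 2,
$$k=\sum F_j+o(1),\qquad(L-a_j)F_j\to0,\qquad\|F_j\|^2\to\alpha_j .$$
Hence $R_zk=\sum F_j/(z-a_j)+o(1)$. Put $H_j=\sum_iF_i/(b_j-a_i)$. Expanding (6.8) in partial fractions gives, in trace norm,
$$K_z^p=\sum_{j=0}^N\frac{F_j\otimes F_j}{\alpha_j(z-a_j)}-\sum_{j=1}^N\frac{H_j\otimes H_j}{\beta_j(z-b_j)}+o(1).$$
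Since $K_z^p$ has rank one, (6.7) bounds its trace norm by $C|\operatorname{Im}z|^{-2}$ for bounded $z$. Dominated convergence in (2.4) then gives, for $\phi\in C_c^\infty$,
$$T_kK[\phi]T_k^*=\sum_j\frac{\phi(a_j)}{\alpha_j}F_j\otimes F_j-\sum_j\frac{\phi(b_j)}{\beta_j}H_j\otimes H_j+o(1). \tag{6.9}$$

Lemma 5.1 and the power series of $k$ give
$$\|T_kJ_sg-J_sT_kg\|\le C\varepsilon(1-r)^{-3}\|g\|_L. \tag{6.10}$$
Taking $g=1$ shows that $J_sk=k+o(1)$. Let $g=\sum a_jF_j$. Then $Lg$ is bounded, and
$$\langle L[u^s]k,J_sg\rangle=\langle J_s^*k,Lg\rangle\to\sum\alpha_ja_j^2 .$$
Both $\|g\|^2$ and, by (6.6), $\|L[u^s]k\|^2$ have the same limit. Therefore, in $L^2$ and uniformly in $s$,
$$k=\sum J_sF_j+o(1),\qquad T_{u^s}k=\sum a_jJ_sF_j+o(1). \tag{6.11}$$

**Step 4: the gluing conditions.** Fix $j\ge1$. Choose $\psi\in C_c^\infty$ equal to $1$ near $[b_j,a_j]$ and to $0$ near the rest of $\overline E$. For $s,s'\in\Sigma$ let $\phi=\psi e_s\overline{e_{s'}}$ and $\tilde J_s=J_se_s(L)$. By (6.2),
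$$J_sK[\phi]J_{s'}^*=\tilde J_s\psi(L)\tilde J_{s'}^*-S\tilde J_s\psi(L-\varepsilon)\tilde J_{s'}^*S^* .$$
Conjugation by $S$ does not change $\operatorname{diag}$, so
$$\big|\operatorname{diag}\big(T_kJ_sK[\phi]J_{s'}^*T_k^*\big)\big|\le\frac P2\sum_n|\psi(\lambda_n)-\psi(\lambda_n-\varepsilon)|\,\big(|J_sf_n|^2+|J_{s'}f_n|^2\big).$$
The $J_sf_n$ are the eigenfunctions of $L[u^s]$. For small $\varepsilon$, the quotient $|\psi(y)-\psi(y-\varepsilon)|/\varepsilon$ is bounded by a fixed function in $C_c(\mathbb R)$ that vanishes on $E$. By (6.3), the right side tends to zero in $L^1(m)$.

We now interchange $T_k$ with $J_s$ and $J_{s'}$. For bounded $z$ we have $\|w_z\|_L\le C/|\operatorname{Im}z|$. Also $1=\langle w_z,\bar z-\Pi u\rangle\le C\|w_z\|$, so
$$|G(z)|\ge|\operatorname{Im}z|\,\|w_z\|^2\ge c|\operatorname{Im}z| .$$
By Lemma 2.1, (2.4) and (6.10), the interchange costs $O(\varepsilon(1-r)^{-4})=o(1)$ in trace norm. Put
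$$\mathcal F_s=\alpha_j^{-1/2}e_s(a_j)J_sF_j,\qquad\mathcal H_s=\beta_j^{-1/2}e_s(b_j)J_sH_j .$$
Then (6.9) gives
$$\mathcal F_s\overline{\mathcal F_{s'}}-\mathcal H_s\overline{\mathcal H_{s'}}\to0\quad\text{in }L^1(m).$$
These $L^1$ norms are uniformly bounded, so we may integrate in $s$ and $s'$. Lemma 6.2, applied at each $x$, provides measurable phases $\theta_j(x)$, depending on $\varepsilon$, with
$$\int\Big(\int\big|\mathcal H_s(x)-e^{i\theta_j(x)}\mathcal F_s(x)\big|\,d\nu(s)\Big)^2dm(x)\to0. \tag{6.12}$$

**Step 5: the local profile.** Put $A_i(s,x)=J_sF_i(x)/k(x)$. By (6.11), (6.12) and Cauchy–Schwarz, the vector $(A_i)$ solves (6.1) with phases $\theta(x)+\kappa X-\omega\tau$, up to errors that tend to zero in $L^1(\nu\otimes P\,m)$. The inverse of the matrix of (6.1) is bounded on the compact torus. So (6.5), (6.11) and Lemma 6.1 give
$$\iint\big|u^s(x)-U_E(\theta(x)+\kappa X-\omega\tau)\big|\,P(x)\,d\nu\,dm\to0. \tag{6.13}$$
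By (6.4), $\delta(x_0)=0$. Since $U_E$ is bounded and $u^2\ge U^2+2U(u-U)$, (6.13) and (6.4) also give
$$\min_\theta\int U_E(\theta+\kappa X-\omega\tau)^2\,d\nu\le Z_2(t,x_0). \tag{6.14}$$

**Step 6: conclusion.** Every weak-$*$ limit $\delta$ vanishes, so $\delta^\varepsilon(x;E(t,x))\to0$ in $L^1(\Omega(t))$. Let $\Delta^\varepsilon(x)$ be the minimum appearing in Theorem 4. Let $\Omega_K$ be the part of $\Omega(t)$ where $\sup_\theta|U_{E(t,x)}(\theta)|\le K$.

Choose phases that minimize the $L^1(\nu)$ distance. The difference between $u^s$ and the wave then tends to zero in measure on $\Sigma\times\Omega_K$. Its square is uniformly integrable there, by Section 5. Hence $\int_{\Omega_K}\Delta^\varepsilon dm\to0$.

By (6.14), $\Delta^\varepsilon\le2\int(u^s)^2d\nu+2Z_2(t,\cdot)$ almost everywhere, and the right side is uniformly integrable. Letting $K\to\infty$ proves the asserted limit.

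Finally, let $u_0\in BV$. Then $\chi_0\in BV(\mathbb T\times\mathbb R)$, and so is its shear $\chi_t$. Almost every vertical slice of $\chi_t$ has bounded variation, so $E(t,x)$ has the form (1.2) for almost every $x$. ∎

**Proof of Corollary 5.** Since $u^\varepsilon(t)^2$ is uniformly integrable, it suffices to identify the Young measure, that is, to treat bounded Lipschitz $F$. Let $g\in L^\infty$ vanish outside $\Omega^*(t)$. Continuity of translations in $L^1$ gives, for each $R>0$,
$$\int g\,F(u^\varepsilon(t))\,dm=\int g(x)\,\frac1R\int_0^RF(u^\varepsilon(t,x+\varepsilon X))\,dX\,dm+o(1).$$
Apply Theorem 4 with $\nu$ uniform on $\{0\}\times[0,R]$. It lets us replace the inner average by $R^{-1}\int_0^RF(U_E(\theta^\varepsilon(x)+\kappa X))\,dX$. For $x\in\Omega^*(t)$, the Kronecker–Weyl theorem shows that this average tends to the mean over $\mathbb T^N$ as $R\to\infty$, uniformly in the initial phase. Dominated convergence completes the proof. ∎
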